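\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\Id}{\mathbf 1}
\newcommand{\case}[1]{\medskip\noindent\fbox{#1}\par\smallskip}

\title{Sharp Sobolev estimates for averages over surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study convolution with a smooth compactly supported measure on an arbitrary $C^\infty$ surface in $\R^3$. For all $1<p\le q<\infty$ we find, up to the endpoint, the range of $\alpha$ for which this operator maps $L^p$ to the Sobolev space $L^q_\alpha$. The critical exponent is given by an $\ell^q$ estimate for the areas of sublevel sets in a tiling of the plane by parallelograms.
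\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a real $C^\infty$ function on an open subset of $\R^2$, and let $\psi$ be smooth with compact support in that set. The average over the graph of $\phi$ is
\[ \cA f(x,t)=f*\mu(x,t)=\int f(x-x',t-\phi(x'))\,\psi(x')\,dx'. \]
We ask for which $p,q\in(1,\infty)$ and $\alpha\in\R$ the following holds.

\medskip
\noindent{\bf Sobolev estimate}:
\begin{equation}\label{sob}
\|\cA f\|_{L^q_\alpha(\R^3)}\le C\|f\|_{L^p(\R^3)}.
\end{equation}

For curves in the plane, Seeger \cite{Se} answered the analogous question up to endpoints. For surfaces there are several partial answers.

When the Gaussian curvature does not vanish, the result is classical \cite{Li}. When $p=q=2$, \eqref{sob} is a decay estimate for $\widehat\mu$, and the exponent is known from the work of Varchenko \cite{Va}, Karpushkin \cite{Ka} and Ikromov--M\"uller \cite{IM}.

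When $\alpha=0$, Iosevich, Sawyer and Seeger \cite{ISS} treated convex surfaces of finite type. Mixed homogeneous polynomials were treated by Dendrinos--Zimmermann \cite{DZ} and Schwend \cite{Sc}.

When $\phi$ is real analytic, Greenblatt \cite{G1,G2,G3} proved estimates \eqref{sob} in terms of Newton polygons and sublevel sets. They are sharp in part of the range of $(p,q)$, for surfaces that are sufficiently degenerate.

A complete answer must contain the cone multiplier theorem of Guth, Wang and Zhang \cite{GWZ}, which is essentially the case $\phi(x)=|x|$, $x\ne0$. In this paper we give such an answer, up to the endpoint in $\alpha$, for every smooth surface. We assume no analyticity, convexity, homogeneity or finite type.

\subsection{Sublevel sets in parallelograms}
Translation invariance forces $p\le q$. By duality, \eqref{sob} is equivalent to the same estimate for $(q',p',\alpha)$. So we always assume $1<p\le q\le p'$, and we write
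\[ a=1/p,\qquad b=1/q,\qquad d=a-b. \]
For a bounded open set $\Omega$ in the domain of $\phi$, a parallelogram $Q$, $u\in\R^2$ and $\delta>0$, put
\[ E(Q,u,\delta)=\sup_{t\in\R}\big|\{x\in Q\cap\Omega:|\phi(x)-u\cdot x-t|\le\delta\}\big|. \]

\begin{definition}
Let $\beta\ge0$. Condition $K(\beta)$ holds on $\Omega$, with constant $\cK$, if
\begin{equation}\label{K}
\Big(\sum_jE(Q_j,u,\delta)^q\Big)^{1/q}\le\cK\,\delta^\beta|Q|^{d}
\end{equation}
for all $u$, all $\delta$, and every tiling $\{Q_j\}$ of $\R^2$ by the lattice translates of a parallelogram $Q$. Let $\beta_\phi(x_0)$ be the supremum of the $\beta$ for which $K(\beta)$ holds on some neighborhood of $x_0$.
\end{definition}

The left side of \eqref{K} is $\lesssim\min(1,|Q|^{1-b})$. Hence \eqref{K} is trivial if $\beta=0$ or $\delta\ge1$.

\begin{theorem}\label{main}
Let $1<p\le q\le p'$.
\begin{enumerate}
\item If $\alpha<\beta_\phi(x)-d$ for every $x\in\operatorname{supp}\psi$, then \eqref{sob} holds.
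\item If $\alpha>\beta_\phi(x_0)-d$ for some $x_0$ with $\psi(x_0)\ne0$, then \eqref{sob} fails.
\end{enumerate}
\end{theorem}

\begin{remark}
With $Q$ of unit size, \eqref{K} is the usual uniform sublevel set estimate. Smaller tiles detect many flat pieces of the surface that are parallel to one plane. A related test on convex bodies was proposed for maximal averages by Buschenhenke, Ikromov and M\"uller \cite{BIM}. We do not study the endpoint in $\alpha$.
\end{remark}

At a generic parabolic point the exponent is explicit.

\begin{theorem}\label{fold}
Suppose that $\nabla\phi$ has a Whitney fold at $x_0$, and that the image of the fold curve has nonzero curvature. Then
\[ \beta_\phi(x_0)=\min\Big\{2-\frac2p,\ 1-\frac1p+\frac2{3q}\Big\}. \]
\end{theorem}

To prove Theorem \ref{main}, we cut $\widehat\mu$ at frequency $\la$ into few \emph{blocks}, each an oscillating multiplier supported near a cone. We estimate a block by the wave envelope inequality of \cite{GWZ}. Buschenhenke, Dendrinos, Ikromov and M\"uller \cite{BDIM} used that inequality for a class of oscillating cone multipliers, under a smallness condition on the mixed derivatives of the phase. The device of enlarging a wave envelope until $L^2$ orthogonality applies, at the cost of the ratio of volumes, appears in Gan \cite[Section 3.2]{Gan}.

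Our blocks satisfy no smallness condition, and their estimate contains an extra term. It comes from curves on the surface whose osculating planes are nearly tangent to the surface. The main point is that \eqref{K} controls this term when it is applied at a \emph{lower} frequency.

\subsection{Elementary tools}
We write $x=(s,y)$ and $\xi=\om(-u,-v,1)$. The frequency $\la$ is large, $\e>0$ is small, and $X\lessapprox Y$ means $X\le C_\e\la^{C\e}Y$. Other implicit constants may depend on $\e$. Semialgebraic sets and functions always have complexity bounded in terms of $\e$; see \cite{BCR} for their basic properties.

\begin{lemma}\label{growth}
Suppose that $|P^{(\nu)}|\sim1$ on an interval $I\supset[-B,B]$, and that $|P|\le\delta$ on $[-B,B]$. If $X\ge1$, then $|P(y)|\lesssim X\delta$ for all $y\in I$ with $|y|\le X^{1/\nu}B$.
\end{lemma}

\begin{proof}
A finite difference of order $\nu$ gives $B^\nu\lesssim\delta$. So the Taylor polynomial of degree $\nu-1$ is $O(\delta)$ on $[-B,B]$, and hence $O(X\delta)$ on the larger interval. The remainder there is $O(XB^\nu)$.
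\end{proof}

Call a function \emph{stable} on a set if it vanishes identically there, or has modulus comparable to a constant. The next lemma is a Whitney decomposition around complex roots, in the spirit of \cite{PSt,BN}.

\begin{lemma}\label{strips}
Let $\Sigma\subset[-C,C]^2$ and $F:\Sigma\to\R$ be semialgebraic. Outside a set of measure $O(\la^{-19})$, $\Id_\Sigma$ is a sum of $\lessapprox1$ functions $\Id_{V'}(v)\chi(s,v)$, with $V'$ an interval. For each term there are an interval $V$ with center $v_0$, a number $\ell$, and a real function $S(v)$, with $\ell,|V|\ge\la^{-C}$, such that the following hold in the coordinates $s=S(v)+\ell z_1$, $v=v_0+|V|z_2$.
\begin{enumerate}
\item $\chi$ is supported in $|z_1|\le1$, $v\in V$, and has bounded derivatives.
\item The real points of the bidisc $|z_1|,|z_2|<10$ lie in $\Sigma$.
\item With $g(v)=F_s(S(v),v)$, the functions $F,F_{ss},F_{vv},S',g''$ are holomorphic and stable on this bidisc.
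\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be holomorphic, zero-free and boundedly valent on the unit disc. The image of $\log k$ contains no large disc, so Bloch's theorem gives $|k'(0)/k(0)|\lesssim1$. Now take finitely many algebraic functions of $v$, and let $c$ be small. Make a Whitney decomposition of the $v$-axis relative to the real parts of their zeros and singularities. After discarding measure $O(\la^{-20})$, we get $O(\log\la)$ intervals $V$. On the complex disc of radius $100|V|$, each branch equals its central value times $1+O(c)$.

Choose a nonzero polynomial $P(s,v)$ that vanishes on $\partial\Sigma$ and on $s=\pm C$, with the following property. The functions $F,F_{ss},F_{vv}$ are analytic on $\Sigma\setminus\{P=0\}$, and they continue analytically in $\mathbb C^2\setminus\{P=0\}$, without zeros unless identically zero. Such a $P$ is obtained from the discriminants and extreme coefficients of their defining equations. Let $\rho_i(v)$ be the roots of $P(\cdot,v)$, and let $S_1<S_2<\cdots$ be their distinct real parts. Apply the first paragraph to the leading coefficient of $P$ and to all $S_j-\rho_i$ and $S_j-S_i$.

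In each gap, take a smooth partition of unity in $(s-S_j)/(S_{j+1}-S_j)$, subordinate to intervals $I\subset(0,1)$ of length $c\operatorname{dist}(I,\{0,1\})$. Discard gaps and intervals shorter than $\la^{-20}$. If $I$ has center $x_I$, put $S=S_j+x_I(S_{j+1}-S_j)$ and $\ell=|I|(S_{j+1}-S_j)(v_0)$. Suppose $x_I\le1/2$; the other case is symmetric. No $\operatorname{Re}\rho_i$ lies in the gap, so at $v_0$
\[ |S-\rho_i|\sim|S_j-\rho_i|+x_I|S_{j+1}-S_j|\gtrsim\ell/c. \]
This persists on the complex disc, so $P\ne0$ on the bidisc of radius $20$. The bound for $k'/k$, applied on complex lines, shows that $F,F_{ss},F_{vv}$ are stable. Finally, subdivide $V$ by applying the first paragraph to $S'$ and $g''$.
\end{proof}

Given a function $g$ and an interval $\tau$ with center $v_\tau$, the coordinates \emph{adapted to $\tau$} are
\[ X_1=s,\qquad X_2=y+g'(v_\tau)s,\qquad X_3=t-g(v_\tau)s-v_\tau y. \]
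Let $|g''|\sim1$ and $|g'''|\lesssim1$ on $[-1,2]$, and let $N$ be a power of two. For each dyadic $\theta\subset[0,1]$ of length $1/N$, let $\widehat{f_\theta}$ be supported in the plank
\[ \{\om\sim1,\ v\in2\theta,\ |u-g(v)|\lesssim N^{-2}\}. \]
If $g$ is quadratic, the cone is linearly equivalent to the light cone, and \cite[Theorem 1.1]{GWZ} states that
\begin{equation}\label{gwz}
\Big\|\sum f_\theta\Big\|_4\lesssim_\e N^\e\Big\|\Big(\sum|f_\theta|^2\Big)^{1/2}\Big\|_4.
\end{equation}
For a dyadic interval $\tau$ and dyadic $\si\in[1/N,|\tau|]$, put $f_\tau=\sum_{\theta\subset\tau}f_\theta$ and
\begin{gather*}
U_{\tau,\si}=\{|X_1|\le\si^{-2},\ |X_2|\le|\tau|\si^{-2},\ |X_3|\le|\tau|^2\si^{-2}\},\\
S_{\tau,\si}=\sum_{\tau'\subset\tau,\ |\tau'|=\si}|f_{\tau'}|^2,\qquad
[\tau,\si]=\big\|S_{\tau,\si}*|U_{\tau,\si}|^{-1}\Id_{U_{\tau,\si}}\big\|_2^2.
\end{gather*}

\begin{lemma}[Wave envelope estimate]\label{envelope}
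$\|\sum f_\theta\|_4^4\lesssim_\e N^\e\sum_\tau[\tau,1/N]$.
\end{lemma}

For the light cone this is \cite[Theorem 1.3]{GWZ}, and extensions to other cones are in \cite{GM,Ma}. We recall how the uniform version follows from \eqref{gwz}, by the arguments of \cite{GWZ,PS}.

\begin{proof}
The quantity $[\tau,\si]$ changes by a bounded factor if the indicator is replaced by a nonnegative Schwartz weight adapted to the box. We first claim that
\begin{equation}\label{kakeya}
\|S_{\tau,\si}\|_2^2\lesssim\sum_{\tau'\subset\tau}[\tau',\si].
\end{equation}
Fix $\xi$, and put $l(v)=\xi_2+v\xi_3$ and $P(v)=\xi_1+g(v)\xi_3-g'(v)l(v)$. A summand of $S_{\tau,\si}$ located at $v$ has $\xi$ in its spectrum only if $|\xi_3|\lesssim1$, $|l(v)|\lesssim\si$ and $|P(v)|\lesssim\si^2$. Since $P'=-g''l$, these $v$ form at most two intervals. If one has length $n\si$, $n\ge1$, then $|l|\lesssim\si/n$ on it and $|\xi_3|\lesssim n^{-2}$. So the relevant summands lie in $O(1)$ disjoint dyadic intervals $\tau'$, and for each of them $\xi$ is in a fixed dilate of the box dual to $U_{\tau',\si}$. Plancherel's theorem gives \eqref{kakeya}.

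Next, if $\si^{11/10}\le\si'\le\si$, then $[\tau,\si]\lesssim_\e N^\e\|S_{\tau,\si'}\|_2^2$. Indeed, if $|\tau|^3\le\si'^2$, then $g$ is within $O(\si'^2)$ of a quadratic polynomial on $\tau$, and we apply \eqref{gwz} with random signs. Otherwise $\si^2/|\tau|\le\si'$. Then the $f_{\tau'}$ with $|\tau'|=\si'$ are locally orthogonal on $U_{\tau,\si}$, and we apply Young's inequality.

Start at $\si\sim N^{-\e}$ with the Cauchy--Schwarz inequality, and alternate the two estimates $O(\log(1/\e))$ times.
\end{proof}

\section{Sobolev estimates and sublevel sets}

Let $\cA_\la$ have multiplier $\widehat\mu(\xi)\chi_1(\xi_3/\la)$, where $\chi_1$ is a Littlewood--Paley cutoff. Operator norms are from $L^p$ to $L^q$ unless indicated. Where $|(\xi_1,\xi_2)|\ge C(1+|\xi_3|)$, $\widehat\mu$ decays rapidly with all its derivatives. So \eqref{sob} implies $\|\cA_\la\|\lesssim\la^{-\alpha}$, and this bound implies \eqref{sob} for every smaller $\alpha$.

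By modulation invariance, multiplying a convolution kernel by a function with integrable Fourier transform multiplies its norm by at most a constant. By Young's inequality, the part of $\cA_\la$ coming from a set $\Omega'\subset\R^2$ has norm
\begin{equation}\label{young}
\lesssim\la^d|\Omega'|^{1-d}.
\end{equation}

\subsection{Sharp examples}
We prove part (2) of Theorem \ref{main}. Suppose that \eqref{sob} holds. After multiplying the kernel by a smooth function of $x$, we may assume that $\psi\ge0$, and that $\psi\ge1$ on a neighborhood $\Omega$ of $x_0$.

The kernel of $\cA_\la$ has $L^q$ norm $\sim\la^{1-b}$. By Bernstein's inequality this is $\lesssim\la^{3(1-a)-\alpha}$. Hence $\alpha+d\le2(1-a)\le1$, and it is enough to prove $K(\beta)$ for $0\le\beta<\alpha+d$ and $\delta\le1$.

Let $k\ge\Id_{[-1,1]}$ be a Schwartz function with $\widehat k$ compactly supported, and put
\[ f(x,t)=\Id_{Q-Q}(x)\,k\big((t-u\cdot x)/\delta\big). \]
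For $x\in Q_j$ we have $\sup_t\cA f(x,t)\ge E(Q_j,u,\delta)$. The part of $f$ with $|\xi_3|\sim\la$ has $L^p$ norm $\lesssim|Q|^a\delta\la^{1-a}$, and it vanishes if $\la\gg1/\delta$. By Bernstein's inequality in $t$,
\[ \Big(|Q|\sum_jE(Q_j,u,\delta)^q\Big)^{1/q}\lesssim\sum_{1\le\la\lesssim1/\delta}\la^{b-\alpha}|Q|^a\delta\la^{1-a}\lesssim\delta^\beta|Q|^a. \]
Here $\la$ is dyadic, the term $\la=1$ includes the low frequencies, and we used $\beta<1$. This proves $K(\beta)$.

We record three consequences of $K(\beta)$ near a point $x_0$. Normalize $x_0=0$, $\phi(0)=0$ and $\nabla\phi(0)=0$. Squares of side $\delta$, and one square of side $\delta^{1/\nu}$, give
\begin{equation}\label{nec1}
\beta\le2(1-a),\qquad\text{and}\qquad\beta\le\tfrac2\nu(1-d)\quad\text{if }\phi=O(|x|^\nu).
\end{equation}
If $\det D^2\phi(0)=0$, rotate so that $\phi=cy^2+O(|x|^3)$. Cut the square $|s|,|y|\le\delta^{1/3}$ into $\delta^{1/3}\times\delta^{2/3}$ rectangles. On each of them $\phi$ varies by $O(\delta)$, so
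\begin{equation}\label{nec2}
\beta\le1-d-b/3.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Part (1) rests on the following result, proved in Sections 3 and 4.

\begin{proposition}\label{prop}
Suppose that $\psi\in C_c^\infty(\Omega)$, that $|\partial_y^\nu\phi|\sim1$ on $\Omega$ for some $\nu\ge2$, and that $K(\beta)$ holds on $\Omega$ with constant $\cK\ge1$. Assume that $\beta\le2(1-a)$, and that
\[ \textup{(I)}\ \ \beta\le2(1-d)\min\{1/\nu,1/4\},\qquad\text{or}\qquad\textup{(II)}\ \ \nu=2,\ \ \beta\le1-d-b/3. \]
Then $\|\cA_\la\|\lessapprox\cK\la^{d-\beta}$. The bound is uniform when $\phi,\psi$ range over bounded subsets of $C^\infty$ and $\psi$ is supported in a fixed compact subset of $\Omega$.
\end{proposition}

By a partition of unity, it suffices to show that $K(\beta)$ near the origin implies $\|\cA_\la\|\lessapprox\la^{d-\beta}$ when $\psi$ has small support. For $\beta=0$ this is \eqref{young}. Otherwise, by \eqref{nec1}, $\phi$ vanishes to a finite order $\nu\ge2$, and $\nu\le3$ if $\beta>(1-d)/2$. Rotate so that $\partial_y^\nu\phi(0)\ne0$.

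\case{Case 1: $\beta\le(1-d)/2$}
Condition (I) holds by \eqref{nec1}.

\case{Case 2: $\beta>(1-d)/2$ and $\nu=2$}
If $\det D^2\phi(0)=0$, then (II) holds by \eqref{nec2}. Otherwise $\cA_\la$ has norm $O(\la^{-1})$ on $L^2$, norm $O(1)$ on $L^1$, and norm $O(\la)$ from $L^1$ to $L^\infty$. Interpolation gives $\|\cA_\la\|\lesssim\la^{d-2(1-a)}$, which suffices by \eqref{nec1}.

\case{Case 3: $\beta>(1-d)/2$ and $\nu=3$}
We claim that, in suitable linear coordinates, there are weights $w_1,w_2>0$ such that
\[ \phi_j(s,y)=2^j\phi(2^{-jw_1}s,2^{-jw_2}y)\longrightarrow\phi_\infty\quad\text{in }C^\infty_{\rm loc}, \]
with $D^2\phi_\infty\ne0$ away from the origin. If the cubic part of $\phi$ is not the cube of a linear form, take $w_1=w_2=1/3$. Otherwise make it $y^3$. One of the monomials $s^4,s^3y,s^5$ must occur in the Taylor series. If none did, a $\delta^{1/6}\times\delta^{1/3}$ rectangle would give $\beta\le(1-d)/2$. Take $w_2=1/3$, and $w_1=1/4$, $2/9$ or $1/5$ according to the first of these monomials that occurs. Then $\phi_\infty$ is $y^3$ plus a nonzero multiple of that monomial, and the claim follows.

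Put $w=w_1+w_2$. A $\delta^{w_1}\times\delta^{w_2}$ rectangle shows that $\beta\le w(1-d)$. Decompose $\psi$ into dyadic annuli for these dilations, down to $2^j\sim\la$. The central piece has area $\lesssim\la^{-w}$, so \eqref{young} handles it.

The function $\phi_j$ satisfies $K(\beta)$ with constant $\cK_j\sim2^{j(w(1-d)-\beta)}$. Cover the unit annulus by finitely many discs, on each of which some second directional derivative of $\phi_\infty$ stays away from zero. Since $\beta\le\frac23(1-d)\le1-d-b/3$, Proposition \ref{prop} applies with (II) on each disc, uniformly for large $j$. After undoing the scaling, the $j$-th piece has norm
\[ \lessapprox2^{-jw}\,2^{j(w+1)d}\,\cK_j\,(2^{-j}\la)^{d-\beta}\sim\la^{d-\beta}. \]
There are $O(\log\la)$ pieces, so Theorem \ref{main} follows. \qed

\section{Estimates for blocks}

We now work under the hypotheses of Proposition \ref{prop}, and by symmetry only with $\xi_3>0$.

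\subsection{Decomposition}
Up to a rapidly decaying error, we may cut the multiplier of $\cA_\la$ off smoothly to $|\xi|\lesssim\la$, and then multiply its kernel by a fixed bump function. Both operations are bounded on multipliers. After them, a term whose $L^1$ norm on $|\xi|\lesssim\la$ is $O(\la^{-5})$ contributes $O(\la^{-5})$ to the norm. We call such terms negligible. A sharp cutoff to an interval of $v$ is a product of two half-space multipliers, so it is harmless.

Cut the support of $\psi$ into squares $R$ of side $\la^{-\e}$, and fix one. On $3R$, replace $\phi$ and $\psi$ by Taylor polynomials of degree $O(1/\e)$, with error $O(\la^{-20})$. The change in the multiplier is negligible. On $3R$ we still have $|\partial_y^\nu\phi|\sim1$, bounded derivatives, and \eqref{K} for $\delta\ge1/\la$, with constant $O(\cK)$.

\medskip
\noindent{\it Step 1: the integral in $y$.}
For each $s$, mark the endpoints of the $y$-side of $R$ and the real parts of the roots of $\phi_{yy}(s,\cdot)$. Between consecutive marked points, take a Whitney partition of unity by piecewise polynomial bumps of high smoothness. Discard pieces shorter than $\la^{-20}$, and sort the values of $s$ by the dyadic sizes of the length and of $\phi_{yy}$.

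This gives $\lessapprox1$ pieces. Each has a semialgebraic amplitude, supported in $|y-y_0(s)|\le\eta$ and smooth in $y$ at scale $\eta$. The interval $|y-y_0(s)|\le4\eta$ lies in $R$, and on it one of the following holds:
\[ \text{(A)}\ \ |\phi_{yy}|\sim1/h\ \text{ with }\ \la\eta^2/h\ge\la^\e;\qquad\qquad\text{(B)}\ \ \la\eta^2|\phi_{yy}|\lesssim\la^\e. \]
Since $\phi$ is a polynomial, $|\partial_y^j\phi|\lesssim\eta^{2-j}\sup|\phi_{yy}|$ there for $j\ge2$. The phase is $-\om(\phi(s,y)-us-vy)$, and we integrate by parts in $y$.

In case (B) put $B=\eta$ and $h=0$. Up to a negligible term, we may restrict to $|v-\phi_y(s,y_0)|\le\la^{2\e-1}/\eta$. Substitute $y=Y:=y_0(s)+By'$, and fix $y'$ by Minkowski's inequality.

In case (A) put $B=(h/\la)^{1/2}$. Up to a negligible term, we may assume that $v=\phi_y(s,Y)$ for some $Y=Y(s,v)$ with $|Y-y_0|\le2\eta$, and we may cut off to $|y-Y|\lesssim\la^{\e/4}B$. Substitute $y=Y+By'$ and fix $y'$. This changes $\phi(s,Y)-vY$ by a semialgebraic function $\Theta$ with $|\la\Theta|\lessapprox1$. We remove $\Theta$ using
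\[ e^{-i\om\Theta}\,\widehat{\Id_{[0,1]}}(\om/\la)=\int\Id_{[0,1]}(z-\la\Theta)\,e^{-i\om z/\la}\,dz, \]
where $\widehat{\Id_{[0,1]}}$ has no zeros in $[1/2,2]$. We then fix $z$; the factor $e^{-i\om z/\la}$ is a translation.

In both cases put $F(s,v)=\phi(s,Y)-vY$, so that $Y=-F_v$. What remains is $B\int e^{-i\om(F-us)}\,ds$, taken against a bounded semialgebraic amplitude supported in $|v|\le C$. By the layer cake formula, we may take this amplitude to be the indicator function of a semialgebraic set $\Sigma$.

\medskip
\noindent{\it Step 2: the integral in $s$.}
Apply Lemma \ref{strips} to $\Sigma$ and $F$. It now suffices to bound by $\cK\la^{d-\beta}$ the norm of each \emph{block}
\begin{equation}\label{block}
m(\xi)=B\chi_1(\om/\la)\int e^{-i\om(F(s,v)-us)}\chi(s,v)\,ds,
\end{equation}
where $\chi_1$ now denotes a bump function on $[1/2,2]$. Let $\zeta$ and $\gamma$ be the sizes of $S'$ and $g''$, and put
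\[ W=\min(|V|,\ell/\zeta),\qquad M=\la^\e\big(1+\la\ell^2\sup|F_{ss}|\big),\qquad\De=M/(\la\ell). \]
Thus $W$ is the width of the strip in the $v$ direction. On the enlarged strip $|z_1|,|z_2|\le5$, Cauchy's estimates give
\begin{equation}\label{cauchy}
|\partial_s^i\partial_v^j(F_s-g)|\lesssim\frac{\De}{\ell^iW^j},\quad|\partial_s^i\partial_v^jF_{vv}|\lesssim\frac h{\ell^iW^j},\quad|\partial_s^i\partial_v^j\chi|\lesssim\frac1{\ell^iW^j}.
\end{equation}
Also $|F_{vv}|\sim h$ and $|g^{(j+2)}|\lesssim\gamma|V|^{-j}$. Step 1 shows that
\begin{gather}
|\phi(s,y)-vy-F(s,v)|\lessapprox1/\la\qquad\text{for }|y-Y(s,v)|\le B,\label{flat}\\
hW\lesssim\eta\ \text{ in case (A)},\qquad BW\lessapprox1/\la\ \text{ in case (B)}.\label{width}
\end{gather}
Let $N\ge1$ be the least power of two such that $\si=|V|/N$ satisfies $\gamma\si^2\le\De$. Then $N\le\la^C$. Define
\[ A=B\ell M^{-1/2},\quad\Pi=\la^3\De\si,\quad G=1+\la hW^2,\quad D=MG\si^2/W^2,\quad L=M|V|/W. \]
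The block will have size $A$ on $N$ planks of volume $\Pi$. The kernel of one plank will occupy $D$ dual boxes, and $L$ is the extra term mentioned in the introduction.

By \eqref{cauchy},
\begin{equation}\label{curv}
\gamma\lesssim|F_{svv}|+\De/W^2\lesssim\De(\la h+W^{-2}).
\end{equation}
If $N>1$, then $\gamma\si^2\sim\De$. If $N=1$, then $\si\ge W$. In either case
\begin{equation}\label{DM}
D\gtrsim M.
\end{equation}

\subsection{Sharp examples}
Let $\tau\subset3V$ be an interval of length $n\si$, $n\ge1$, and put $w=\min(W,n\si)$. In the coordinates adapted to $\tau$, let
\[ \tau^*=\{|X_1|\le(\la\De n^2)^{-1},\ |X_2|\le(\la n\si)^{-1},\ |X_3|\le\la^{-1}\}. \]
For $k\in\{1,n\}$ put
\[ w_k=\min(W,n\si/k),\qquad y_k=(\la w_k)^{-1}+(h/\la)^{1/2}. \]
Let $Z_k(\tau)$ be the set of $(s,y,t)$ such that, for some $v\in\tau$,
\[ |s-S(v)|\le\ell,\qquad|y-Y(s,v)|\lessapprox y_k,\qquad|t-F(s,v)-vy|\lessapprox1/\la. \]

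\begin{lemma}\label{cover}
Tile the $(X_1,X_2)$-plane by translates of the base of $k^2\tau^*$. The set $Z_k(\tau)$ lies above $\lessapprox n^4D$ tiles if $k=1$, and above $\lessapprox D+L$ tiles if $k=n$. Above each tile, $X_3$ varies by $\lessapprox k^2/\la$ on $Z_k(\tau)$.
\end{lemma}

\begin{proof}
Let $e_1,e_2,e_3$ be the half-sides of $k^2\tau^*$, so that $e_1\le(\la\De)^{-1}\le\ell$. The variable $s$ ranges over an interval of length $\lesssim\ell+\zeta n\si\sim\ell n\si/w$. So there are $O(Mn^3\si/(wk^2))$ slabs $|s-s_0|\le e_1$ to consider. In one slab, $v$ lies in an interval $I$ of length $O(w)$. By \eqref{cauchy},
\begin{align*}
F(s,v)&=F(s_0,v)+(s-s_0)g(v)+O(1/\la),\\
Y(s,v)&=Y(s_0,v)-(s-s_0)g'(v)+O(1/(\la W)).
\end{align*}
The vector $(s-s_0)(1,-g'(v),g(v)-vg'(v))$ lies in $Ck^2\tau^*$, because $\gamma\si^2\le\De$. Subtracting it moves a point of $Z_k(\tau)$ to a point $(s_0,y,t)$ with
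\[ |y-Y(s_0,v)|\lessapprox y_k,\qquad|t-F(s_0,v)-vy|\lessapprox1/\la. \]
These $y$ lie in an interval of length $\lessapprox y_k+hw\lesssim(\la w_k)^{-1}+hw$. Dividing by $e_2$ and summing over the slabs, we bound the number of tiles by
\[ \frac{Mn^3\si}{wk^2}+\frac{Mn^4\si^2}{k^4}\Big(\frac1{ww_k}+\la h\Big). \]
Since $w\ge w_k\ge\min(W,\si)$, \eqref{DM} gives the two stated bounds.

For the last assertion, let $\Phi(y)=\max_{v\in I}(F(s_0,v)+vy)$ if $F_{vv}\le0$, and take the minimum if $F_{vv}>0$. For the points above, with $Y=Y(s_0,v)$,
\[ |\Phi(y)-F(s_0,v)-vy|\lesssim\min\{w|y-Y|,\ |y-Y|^2/h\}\lessapprox k/\la, \]
because $w\le kw_k$. The function $\Phi(y)-v_\tau y$ has Lipschitz constant at most $n\si=e_3/e_2$. The assertion follows.
\end{proof}

\begin{lemma}\label{test}
For $n=1$ and $n=N$ we have $A\Pi^dD^{b-1/2}n^{3a+b-3}\lessapprox\cK\la^{d-\beta}$.
\end{lemma}

\begin{proof}
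Take $\tau\subset V$ of length $n\si$. Let $\mathcal E\subset R$ be the set of $(s,y)$ such that $|s-S(v)|\le\ell$ and $|y-Y(s,v)|\le B$ for some $v\in\tau$. For $s$ in an interval of length $\sim\ell n\si/w$, the allowed $v$ fill an interval of length $\sim w$. Therefore
\[ |\mathcal E|\gtrsim\frac{\ell n\si}w(B+hw)\sim nAM^{1/2}\Big(\frac{\si^2}{w^2}+\la h\si^2\Big)^{1/2}\ge nAD^{1/2}. \]
By \eqref{flat} and \eqref{width}, the graph of $\phi$ over $\mathcal E$ lies in $Z_1(\tau)$. Apply \eqref{K} to the tiling of Lemma \ref{cover}, with slope $(g(v_\tau),v_\tau)$ and $\delta=\la^{C\e-1}$. The tiles have area $\sim\la/(\Pi n^3)$, so H\"older's inequality gives
\[ nAD^{1/2}\lessapprox(n^4D)^{1-b}\,\cK\la^{-\beta}\big(\la/(\Pi n^3)\big)^d. \]
Rearranging proves the lemma.
\end{proof}

\subsection{Upper bounds}
By van der Corput's lemma, $|m|\lessapprox A$. Integration by parts shows that $m$ is negligible outside $|u-g(v)|\le\De$. We cut it off smoothly to $|u-g(v)|\le2\De$ and call the resulting operator $T$.

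\begin{lemma}\label{upper}
At the following points $(a,b)$, the norm of $T$ is $\lessapprox A\Pi^{a-b}$ times the indicated quantity:
\[
\begin{array}{ccccc}
P_2=(\frac12,\frac12)&P_4=(\frac34,\frac34)&P_1=(1,1)&P_6=(\frac56,\frac12)&P_\infty=(1,0)\\[3pt]
1&(D+L)^{1/4}&ND^{1/2}&1&D^{-1/2}
\end{array}
\]
\end{lemma}

\begin{proof}
The bound at $P_2$ is Plancherel's theorem. The kernel of $m$ is a constant times
\begin{equation}\label{kernel}
B\iint e^{i\om(t-vy-F(s,v))}\chi(s,v)\chi_1(\om/\la)\,\om\,dv\,d\om.
\end{equation}
Van der Corput's lemma in $v$ bounds this by $B\la^2WG^{-1/2}=A\Pi D^{-1/2}$. This is the bound at $P_\infty$.

Split $V$ into $N$ intervals $\theta$ of length $\si$. Write $T=\sum T_\theta$, using smooth cutoffs in $v$ supported in $2\theta$. The kernel of $T_\theta$ is \eqref{kernel} with this cutoff inserted, convolved with an $L^1$-normalized bump adapted to $\theta^*$. On $v$-intervals of length $\min\{W,\si,(\la h)^{-1/2}\}$, the function $F$ is affine up to $O(1/\la)$ and the amplitude is smooth. Integrating by parts on these intervals shows that the kernel of $T_\theta$ is supported in $Z_1(2\theta)+\la^\e\theta^*$, apart from a tail of $L^1$ norm $O(\la^{-C})$ with $C$ as large as we like.

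By Lemma \ref{cover}, this set has measure $\lessapprox D/\Pi$. The kernel has $L^2$ norm $\lessapprox A\Pi^{1/2}$, so its $L^1$ norm is $\lessapprox AD^{1/2}$. Summing over $\theta$ gives the bound at $P_1$.

If $N=1$, the remaining bounds follow from interpolation and Bernstein's inequality. Let $N>1$. A linear change of variables takes the multipliers of the $T_\theta$ to the setting of Lemma \ref{envelope}, with bounds on all derivatives of $g$. In these variables $\Pi\sim N^{-3}$. The restriction theorem for cones \cite{St,Gr} gives $\|f\|_6\lesssim N^{-1}\|f\|_2$ when $\widehat f$ is supported in the union of the planks. By duality this is the bound at $P_6$.

For $P_4$ we estimate $T$ on $L^4$. For a dyadic $\tau\subset V$ of length $n\si$, the box in Lemma \ref{envelope} is comparable, in the original variables, to $U=n^2\tau^*$. Put
\[ \mathcal S_\tau f(z)=\Big(\frac1{|U|}\int_{z+U}\sum_{\theta\subset\tau}|T_\theta f|^2\Big)^{1/2}. \]
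Then $\|\mathcal S_\tau f\|_2\lessapprox A\|f\|_2$. For $\theta\subset\tau$ we have $\theta^*\subset CU$. So, by Lemma \ref{cover} with $k=n$, the kernels of all these $T_\theta$ are supported, up to the same tails, in one union $Z$ of $\lessapprox D+L$ translates of $U$. On $z+U$ we may therefore replace $f$ by $f\Id_{z+U-Z}$. Plancherel's theorem gives
\[ \|\mathcal S_\tau f\|_\infty\lessapprox A\big(|U-Z|/|U|\big)^{1/2}\|f\|_\infty\lessapprox A(D+L)^{1/2}\|f\|_\infty. \]
Since $\mathcal S_\tau f$ is the norm of a linear Hilbert space valued operator, interpolation gives $\|\mathcal S_\tau f\|_4\lessapprox A(D+L)^{1/4}\|f\|_4$.

Finally, $\mathcal S_\tau f$ depends only on a smooth projection $f^\tau$ of $f$ to $\om\sim\la$, $v\in3\tau$. For fixed $n$, interpolation between $L^2$ and $L^\infty$ gives $\sum_\tau\|f^\tau\|_4^4\lesssim\|f\|_4^4$. By Lemma \ref{envelope},
\[ \|Tf\|_4^4\lessapprox\sum_\tau\|\mathcal S_\tau f^\tau\|_4^4\lessapprox A^4(D+L)\|f\|_4^4.\qedhere \]
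\end{proof}

The points $P_4,P_6,P_\infty$ lie on the line $3a+b=3$. Let $C_0$ be a large constant. If $L\le C_0D$, interpolation in the triangles $P_2P_4P_\infty$ and $P_4P_1P_\infty$ gives
\begin{equation}\label{untwisted}
\|T\|\lessapprox A\Pi^dD^{b-1/2}N^{(3a+b-3)_+}.
\end{equation}
This is $\lessapprox\cK\la^{d-\beta}$ by Lemma \ref{test}. In the triangle $P_2P_6P_\infty$, \eqref{untwisted} holds whatever the size of $L$.

\section{Twisted blocks}

Call a block \emph{twisted} if $L>C_0D$, and fix such a block. Put $r=W/|V|$. The condition says that $N^2r>C_0G$. By \eqref{DM} we have $r<1$, so $W=\ell/\zeta$. Also $N>1$, so $\gamma\si^2\sim\De$. Define
\[ \rho=\zeta|V|=\ell/r,\qquad H=\De N^2\rho\sim\gamma|V|^2\rho,\qquad\La=\la H=MN^2/r. \]
Then
\begin{equation}\label{tw}
\La r^2>C_0MG,\qquad\text{and hence}\qquad h+\De\zeta/W\lesssim H/(C_0|V|^2).
\end{equation}
Let $J=\rho H/|V|$ and $\mathcal U=\rho B(\la/J)^{a-b}$. Substituting in Lemma \ref{upper}, we find that the norm of $T$ is $\lessapprox\mathcal U$ times
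\begin{equation}\label{table}
\begin{array}{ccccc}
P_2&P_4&P_1&P_6&P_\infty\\[3pt]
rM^{-1/2}&r^{3/4}M^{-1/4}&G^{1/2}&r^{1/2}\La^{1/6}&\La rG^{-1/2}.
\end{array}
\end{equation}

\subsection{Sharp examples}
The new examples are strips around the curve
\[ v\longmapsto(S,Y,F+vY),\qquad v\in V, \]
which lies on the surface. Here $F$ and $Y$ are evaluated at $(S(v),v)$.

\begin{lemma}\label{low}
Let $1\le k\le\La$ and $B'\lessapprox H/(k|V|)$. Suppose that, for all $v\in V$,
\[ |\phi(S,y)-vy-F|\lessapprox H/k\qquad\text{whenever }|y-Y|\le B',\ (S,y)\in3R. \]
Then $\ \mathcal U\,(B'/B)(\La/k)^{-\beta}k^{2a-b-1}\lessapprox\cK\la^{d-\beta}$.
\end{lemma}

\begin{proof}
Differentiate along the curve. By \eqref{cauchy} and \eqref{tw},
\[ Y'=-F_{sv}S'-F_{vv}=-g'(v)S'+O\big(H/(C_0|V|^2)\big). \]
On a fixed proportion of $V$, the main term has constant sign and size $\gtrsim\gamma|V|\zeta\sim H/|V|^2$. Since $(S,Y)\in R$, the side of $R$ is $\gtrsim H/|V|$. After shrinking $B'$ by a factor $\la^{C\e}$, we may thus assume that $B'\le H/(k|V|)$ and that the strip
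\[ \{(S(v),y):v\in V,\ |y-Y|\le B'\} \]
lies in $3R$. Its area is $\sim\rho B'$.

In the coordinates adapted to $V$, the curve satisfies $|X_1'|\sim\rho/|V|$ and $|X_2'|\lesssim H/|V|^2$. Moreover,
\[ X_3'=\big(g(v)-g(v_0)-g'(v_0)(v-v_0)\big)S'+(v-v_0)X_2'=O(H/|V|). \]
Tile the $(X_1,X_2)$-plane by rectangles of size $\rho/k\times H/(k|V|)$. The strip meets $O(k)$ of them. On the part of the strip in one tile, $\phi-g(v_0)s-v_0y$ varies by $\lessapprox H/k$, since $|v-v_0|B'\le H/k$. By \eqref{K} and H\"older's inequality,
\[ \rho B'\lessapprox k^{1-b}\,\cK\,(H/k)^\beta(J/k^2)^d. \]
This is the claimed estimate.
\end{proof}

The width $B'$ can be taken larger than $B$, because flat segments grow as the frequency is lowered. In case (A), put $W_*=\min(\eta/h,|V|)$ and $\Ga=1+\la hW_*^2$. In case (B), put $\Ga=1$. By \eqref{width} and \eqref{tw},
\begin{equation}\label{Gamma}
\Ga r^2\le G\lesssim\Ga,\qquad\La_1:=\La/\Ga\ge1,\qquad B\lessapprox G^{1/2}/(\la W).
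\end{equation}
For $|y-Y|\le B\Ga^{1/2}$ we have $|\phi(S,y)-vy-F|\lessapprox\Ga/\la$. In case (B) this is \eqref{flat}. In case (A) it follows from Taylor's formula, since $B\Ga^{1/2}\le2\eta$. Furthermore,
\[ B\Ga^{1/2}|V|/H\lessapprox\varrho:=(G\Ga)^{1/2}/(\La r), \]
and \eqref{tw} and \eqref{Gamma} give
\begin{equation}\label{varrho}
\La_1^{-1}\le\varrho\le\La_1^{-1/2},\qquad\varrho\lesssim(\La_1r)^{-1}.
\end{equation}
Assume (I), and put $\kappa=\beta/(2(1-d))\le\min\{1/\nu,1/4\}$. By Lemma \ref{growth}, we may use $B'=B\Ga^{1/2}(\La_1/k)^\kappa$ in Lemma \ref{low}, provided that
\begin{equation}\label{admissible}
1\le k\le\La_1,\qquad(\La_1/k)^\kappa\varrho k\lesssim1.
\end{equation}
For such $k$ we obtain $\mathcal U\,\mathcal T(a,b)\lessapprox\cK\la^{d-\beta}$, where
\begin{equation}\label{T}
\mathcal T(a,b)=\Ga^{1/2-2\kappa(1-d)}\,(\La_1/k)^{\kappa(2d-1)}\,k^{2a-b-1}.
\end{equation}
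For fixed $\kappa$ and $k$, $\log\mathcal T$ and $\log\mathcal U$ are affine in $(a,b)$. We may therefore compare $\mathcal T$ with \eqref{table} at the vertices of a triangle and interpolate.

We need one more geometric fact.

\begin{lemma}\label{rigid}
We have $\La_1r^3\lesssim M$. If $\nu=2$, then $\La r^3\lesssim M$.
\end{lemma}

\begin{proof}
Use the first inequality in \eqref{curv} at a point of the curve. If $\gamma\lesssim\De/W^2$, then $Nr\lesssim1$, and so $\La r^3=MN^2r^2\lesssim M$.

Otherwise $\gamma\lesssim|F_{svv}|$. Then we are in case (A), and $F_{vv}=-1/\phi_{yy}(s,Y)$. If $\nu=2$, this gives $\gamma\lesssim|F_{svv}|\lesssim1\sim h$. But $h\lesssim\gamma\rho/C_0$ by \eqref{tw}, which is a contradiction for large $C_0$.

For general $\nu$, we have $|F_{vvv}|=|\phi_{yyy}/\phi_{yy}^3|\lesssim h^2/\eta$. Cauchy's estimate in $z_2$ gives $|F_{svv}S'+F_{vvv}|\lesssim h/|V|$. Hence $\gamma\zeta\lesssim h/W_*$. Since $W\lesssim W_*$,
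\[ \La r^3\sim\la\gamma\zeta W^3\lesssim\la hW_*^2\le\Ga.\qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
By Section 3, it remains to treat twisted blocks when $(a,b)$ satisfies $3a+b\ge3$ or lies in the triangle $P_2P_4P_6$. By Lemma \ref{rigid}, the entry of \eqref{table} at $P_4$ is $\lesssim\La_1^{-1/4}$.

\case{Case 1: $3a+b\ge3$}
Here $\beta\le2(1-a)\le(1-d)/2$, so (I) holds in any case. Choose $k$ with $(\La_1/k)^\kappa\varrho k=1$. By \eqref{varrho}, this $k$ satisfies \eqref{admissible}.

The point $(a,b)$ lies on the segment from $P_\infty$ to $(1-c,1-c)$, where $c=(1-a)/(1-d)$. We have $\kappa\le c\le1/4$. At $P_\infty$,
\[ \mathcal T=\Ga^{1/2}/\varrho=\La rG^{-1/2}, \]
which is the entry of \eqref{table}. At $(1-c,1-c)$,
\[ \mathcal T=\Ga^{1/2-2\kappa}(\La_1/k)^{-\kappa}k^{-c}\ge\big(\Ga^{1/2}\big)^{1-4c}\big(\La_1^{-1/4}\big)^{4c}. \]
Since $G\lesssim\Ga$, this dominates the bound obtained by interpolating between $P_1$ and $P_4$. Therefore $\|T\|\lessapprox\mathcal U\,\mathcal T(a,b)\lessapprox\cK\la^{d-\beta}$.

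\case{Case 2: the triangle $P_2P_4P_6$, under (I)}
Take $k=\max(1,\La_1r^2)$. Then \eqref{admissible} holds by \eqref{varrho}, even with $\kappa$ replaced by $1/2$. Since $d\le1/3$ in this triangle, \eqref{T} decreases in $\kappa$. So the values of $\mathcal T$ at $P_2,P_4,P_6$ are at least
\[ (\La_1k)^{-1/4},\qquad\La_1^{-1/4},\qquad\Ga^{1/6}\La_1^{-1/12}k^{1/4}. \]
Lemma \ref{rigid} gives $\La_1kr^4\lesssim M^2$, so the first value is $\gtrsim rM^{-1/2}$. The second dominates the entry at $P_4$. The third is at least $r^{1/2}\La^{1/6}$, because $k\ge\La_1r^2$. Interpolation finishes this case.

\case{Case 3: the triangle $P_2P_4P_6$, under (II)}
Take $k=\max(1,\La r^3)$. Then $k\lesssim M$ by Lemma \ref{rigid}. By \eqref{flat} and Lemma \ref{growth} with $\nu=2$, the flatness hypothesis of Lemma \ref{low} holds with $B'=B(\La/k)^{1/2}$. By \eqref{Gamma} and \eqref{tw},
\[ B'k|V|/H\lessapprox\big(Gk/(\La r^2)\big)^{1/2}\lesssim1. \]
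Since $\beta\le1-d-b/3$, Lemma \ref{low} gives
\[ \mathcal U\,(\La/k)^{d+b/3-1/2}\,k^{2a-b-1}\lessapprox\cK\la^{d-\beta}. \]
At $P_2,P_4,P_6$ the factor multiplying $\mathcal U$ equals
\[ (\La/k)^{-1/3}k^{-1/2},\qquad(\La/k)^{-1/4}k^{-1/4},\qquad k^{1/6}. \]
These dominate the corresponding entries of \eqref{table}, because $\La/k\le r^{-3}$ and $\La r^3\le k\lesssim M$. Interpolation finishes this case.

\medskip
Summing over the $\lessapprox1$ blocks and squares proves Proposition \ref{prop}. \qed

\subsection{Proof of Theorem \ref{fold}}
The upper bound for $\beta_\phi(x_0)$ is given by \eqref{nec1} and \eqref{nec2}. By part (2) of Theorem \ref{main}, it suffices to prove the matching estimate for $\cA_\la$ when $\psi$ has small support.

Choose coordinates in which $\phi_{yy}\ne0$ and the fold curve is not tangent to the $y$-axis. Stationary phase in $y$ reduces the multiplier to integrals \eqref{block} with $B=\la^{-1/2}$, $h\sim1$ and smooth amplitudes. The hypotheses say that
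\[ F_s=g_0(v)+(s-S_0(v))^2F_1(s,v), \]
where $F_1$, $S_0'$ and $g_0''$ do not vanish. Decompose into the strips $|s-S_0|\sim\ell$, $\la^{-1/3}\le\ell\lesssim1$, and the central strip $|s-S_0|\lesssim\la^{-1/3}$.

Lemmas \ref{cover} and \ref{upper} use only \eqref{cauchy}, the bounds on $F_{vv},S',g$, and $|m|\lessapprox A$. All of these hold here, with $|V|\sim\zeta\sim\gamma\sim1$. Up to factors $\la^{C\e}$,
\[ \si=W=N^{-1}=\ell,\quad A=\la^{-1}\ell^{-1/2},\quad\Pi=\la^3\ell^3,\quad D=\la^2\ell^5,\quad L=\la\ell^2\le D. \]
So \eqref{untwisted} holds. Its right side is a power of $\ell$, so we check the two extreme values. At $\ell\sim1$ it is $\la^{d-2(1-a)}$. At $\ell=\la^{-1/3}$ it is $\la^{d-(1-d-b/3)}$ if $3a+b\le3$, and $\la^{d-2(1-a)-b/3}$ otherwise. This proves the theorem. \qed

\end{document}
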